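\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Norms on higher rank lattices]{Conjugation-invariant norms on higher rank lattices are stably bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stable commutator length is dual to quasimorphisms, and Burger and Monod showed that both vanish on higher rank lattices. General conjugation-invariant norms are dual to the much larger class of partial quasimorphisms. We prove that on every irreducible lattice in a higher rank semisimple Lie group with finite center, cocompact or not, every conjugation-invariant norm has zero stabilization and every semi-homogeneous partial quasimorphism vanishes. More precisely, fix a non-central element $s$. Up to a bounded remainder, every element of word length $n$ is a product of $O(n/\log n)$ conjugates of $s^{\pm1}$. When the center is infinite, we obtain an exact duality between arbitrary conjugation-invariant norms and ordinary quasimorphisms. We also give consequences for Hamiltonian actions of lattices in all dimensions.
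\end{abstract}

\maketitle

\section{Definitions and Results}

\subsection{Definitions}
The following notion is due to Burago, Ivanov and Polterovich.

\begin{defi}[\cite{BIP}]
A \emph{conjugation-invariant pseudo-norm} on a group $\Gamma$ is a function $\nu\colon\Gamma\to[0,\infty)$ with $\nu(1)=0$ and
\[
\nu(f^{-1})=\nu(f)=\nu(gfg^{-1}),\qquad \nu(fg)\le\nu(f)+\nu(g)\qquad(f,g\in\Gamma).
\]
It is a \emph{norm} if it vanishes only at $1$. Its \emph{stabilization} is $s\nu(g)=\lim_n\nu(g^n)/n$. We call $\nu$ \emph{stably bounded} if $s\nu\equiv0$.
\end{defi}

For the commutator length $cl$, Bavard \cite{Bav} showed that $scl(g)>0$ exactly when a homogeneous quasimorphism is non-zero at $g$. Quasimorphisms do not suffice for other norms: there are perfect groups with a stably unbounded norm and no non-zero homogeneous quasimorphism \cite{BK,Ka1}. The right substitute first arose in Floer theory \cite{EP}.

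\begin{defi}
A function $\phi\colon\Gamma\to\R$ is a \emph{partial quasimorphism} if, for some conjugation-invariant pseudo-norm $\nu$,
\begin{equation}\label{pqm}
|\phi(fg)-\phi(f)-\phi(g)|\le\min\{\nu(f),\nu(g)\}\qquad(f,g\in\Gamma).
\end{equation}
It is \emph{semi-homogeneous} if $\phi(g^n)=n\phi(g)$ for all $g\in\Gamma$ and $n\ge0$.
\end{defi}

Ordinary quasimorphisms correspond to bounded $\nu$, and the subset-controlled quasimorphisms of \cite{Ka2} to multiples of fragmentation norms. Kawasaki \cite{Ka2} proved that, on groups with a certain displacement property, every element with $s\nu(g)>0$ is detected by a homogeneous partial quasimorphism. K\k{e}dra \cite{Ke} proved the same for all conjugation-invariant word norms. These theorems identify two existence problems, but they do not decide either of them for a given group. We decide them for the following groups.

\begin{defi}\label{hrl}
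A \emph{higher rank lattice} is an irreducible lattice in a connected semisimple real Lie group $G$ which has finite center, no compact factors, and real rank at least $2$.
\end{defi}

\begin{thm}[Burger--Monod \cite{BM1,BM2}]\label{BM}
Every homogeneous quasimorphism on a higher rank lattice is zero. In particular, commutator length is stably bounded.
\end{thm}

A dynamical approach to this theorem was given recently in \cite{CR}. Much less is known about other norms. Gal and K\k{e}dra \cite{GK} used bounded generation to show that all conjugation-invariant norms on certain Chevalley groups are bounded, and asked whether this holds for all higher rank lattices; see also \cite{KLM}. Cocompact lattices are not boundedly generated \cite{CRRZ}. For them, the only boundedness theorem we know is that of Avni and Meiri \cite{AM}. It assumes the Generalized Riemann Hypothesis and treats certain spin groups of quadratic forms in at least $17$ variables. To our knowledge, it was not known whether a cocompact lattice in $\mathrm{SL}_3(\R)$, for example, can carry a stably unbounded norm.

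\subsection{Results}
Let $|\cdot|_S$ be the word length with respect to a finite symmetric generating set $S$. Throughout the paper, $\lambda$ is the increasing function
\[
\lambda(t)=\frac{t}{\log(2+t)}\qquad(t\ge0).
\]

\begin{thm}[Main theorem]\label{main}
Let $\Gamma$ be a higher rank lattice and $S$ a finite symmetric generating set. There is a constant $C$ with the following property. For every non-central $s\in\Gamma$, every $\gamma\in\Gamma$ can be written as
\[
\gamma=\gamma_0\,\sigma_1\cdots\sigma_k,\qquad k\le C\lambda(|\gamma|_S),\qquad |\gamma_0|_S\le e^{C|s|_S},
\]
where each $\sigma_j$ is conjugate in $\Gamma$ to $s$ or $s^{-1}$.
\end{thm}

\begin{cor}\label{vanishing}
Let $\Gamma$ be a higher rank lattice.
\begin{enumerate}
\item There is $C=C(\Gamma,S)$ such that every conjugation-invariant pseudo-norm $\nu$ on $\Gamma$ satisfies $\nu(\gamma)\le C\lambda(|\gamma|_S)\max_S\nu$. In particular, $s\nu\equiv0$.
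\item Every semi-homogeneous partial quasimorphism on $\Gamma$ is zero.
\item Let $W$ be a non-trivial word. Every element $\gamma$ of the verbal subgroup $W(\Gamma)$ is a product of $O(\lambda(|\gamma|_S))$ values of $W^{\pm1}$. In particular, the stable $W$-length of \cite{CZ} vanishes.
\end{enumerate}
\end{cor}

Thus Theorem \ref{BM} extends from $cl$ to all norms, with an explicit rate. If $G$ has infinite center, its lattices do have quasimorphisms. These turn out to compute every stable norm exactly, which is false for the groups in \cite{BK,Ka1}.

\begin{thm}\label{duality}
Let $\Gamma<G$ be as in Definition \ref{hrl}, except that the center of $G$ may be infinite. For every conjugation-invariant pseudo-norm $\nu$ on $\Gamma$ and every $\gamma\in\Gamma$,
\[
s\nu(\gamma)=\max\{\phi(\gamma):\phi\text{ is a homogeneous quasimorphism on $\Gamma$ and }\phi\le\nu\}.
\]
\end{thm}

\begin{rem}
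Theorem \ref{main} also contains Margulis' normal subgroup theorem \cite{Mar}: the quotient of $\Gamma$ by the normal closure of $s$ has diameter at most $e^{C|s|_S}$. For another use of spectral gap in that theorem see \cite{BGL}, and for related quantitative results see \cite{GMSY}.
\end{rem}

The proof has two halves. The first bounds the average norm of a long singular geodesic segment in $\Gamma\backslash G$. A spectral gap for the centralizer of the flow shows that this norm has bounded variance. A typical segment of length $t$ can then be lengthened by about $\log t$ at bounded cost, by inserting boundedly many conjugates of $s^{\pm1}$. The second half passes from typical segments to all elements of $\Gamma$. A qualitative principle of this kind, proved by measure rigidity, is central to the work of Brown, Fisher and Hurtado \cite{BFH1,BFH2}. Our argument is closer to the random flats of Leuzinger and Young \cite{LY}.

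Section \ref{sec:main} states the two halves and deduces the results above. Sections \ref{sec:average} and \ref{sec:worst} prove them. Section \ref{sec:hofer} applies the results to Hofer's geometry and returns to the question of Gal and K\k{e}dra, which we do not settle.

\section{Proof of the main theorem}\label{sec:main}

We use the structure theory in \cite{Bo,Kn} and the basic facts on lattices in \cite{Rag} freely. The group $\Ad\Gamma$ is a higher rank lattice in $\Ad G$, and the finite kernel of $\Gamma\to\Ad\Gamma$ can be absorbed in $\gamma_0$. So in proving Theorem \ref{main} we assume that
\[
G=\Ad G\subset\mathrm{SL}(\fg),\qquad s\neq1 .
\]
The letter $C$ denotes a positive constant which may change from line to line. It depends only on $G,\Gamma,S$ and fixed auxiliary choices, and \emph{never on $s$}.

Fix a Cartan involution $\theta$, the corresponding maximal compact subgroup $K$ and inner product on $\fg$, a Cartan subspace $\fa$, and simple roots $\alpha_i$. Let $H_i\in\fa$ be the unit vector with $\alpha_i(H_i)>0$ and $\alpha_j(H_i)=0$ for $j\ne i$. Let $d$ be the left-invariant Riemannian metric on $G$ given by the inner product. Put $|g|=d(1,g)$, and let $\|g\|$ be the operator norm on $\fg$. Then $|\exp Y|=\|Y\|$ for $Y\in\fa$, and
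\[
\|g\|\le e^{C|g|},\qquad |g|\le C(1+\log\|g\|),\qquad |gg'g^{-1}|\le\|g\|\,|g'|.
\]
For $r\ge1$, the ball $\{|g|\le r\}$ has volume at most $e^{Cr}$, and it contains at most $e^{Cr}$ elements of any fixed discrete subgroup.

Let $X=\Gamma\backslash G$, and normalize Haar measure so that the induced measure $m$ on $X$ has mass $1$. We use four known theorems. The first two are elementary for cocompact $\Gamma$.
\begin{enumerate}
\item[(K1)] There is $c_0\ge1$ such that $|\gamma|_S\le c_0|\gamma|$ for all $\gamma\in\Gamma$ \cite{LMR}.
\item[(K2)] The function $h(\Gamma g)=d(g,\Gamma)$ belongs to $L^2(X)$; in fact it has exponential tails \cite{KM}, \cite[Section 5]{dlS}.
\item[(K3)] Every simple ideal of $\fg$ has a basis in which $\Gamma$ acts by matrices with algebraic entries. This follows from arithmeticity \cite[Chapter IX]{Mar}.
\item[(K4)] There are $\delta_0>0$ and $l\ge1$ such that, for all $g\in G$ and smooth vectors $\varphi,\psi\in L^2(X)$ of mean zero,
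\[
\Big|\int_X\varphi(x)\psi(xg)\,dm\Big|\le Ce^{-\delta_0|g|}\|\varphi\|_{W^l}\|\psi\|_{W^l},
\]
where $W^l$ is the $L^2$-Sobolev norm of order $l$. This follows from the strong spectral gap of irreducible lattices \cite{KM,KS}; see \cite[Section 1.1]{BEG}.
\end{enumerate}

For a function $\varphi$ on $X$, put
\[
\cN(\varphi)=\|\varphi\|_2+\sup_{x\in X,\ g\ne1}\frac{|\varphi(xg)-\varphi(x)|}{|g|}.
\]
Convolution with a bump function of radius $\varepsilon\le1$ preserves the mean of $\varphi$ and changes $\varphi$ by at most $\varepsilon\cN(\varphi)$. The result has $W^l$-norm at most $C\varepsilon^{-l}\|\varphi\|_2$. Taking $\delta=\delta_0/(2l+1)$ and $\varepsilon=e^{-\delta|g|}$, we obtain from (K4)
\begin{equation}\label{mix}
\Big|\int_X\varphi(x)\psi(xg)\,dm-\int_X\varphi\,dm\int_X\psi\,dm\Big|\le Ce^{-\delta|g|}\cN(\varphi)\cN(\psi).
\end{equation}

For $\psi\in C_c^\infty(G)$, put $\bar\psi(\Gamma g)=\sum_{\gamma\in\Gamma}\psi(\gamma g)$. Then $\int_G\psi(g)\varphi(\Gamma g)\,dg=\int_X\bar\psi\varphi\,dm$. If $\psi$ is supported in $\{|g|\le r\}$ with $r\ge1$, then each coset $\Gamma g$ meets the support in at most $e^{Cr}$ points. Hence
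\begin{equation}\label{period}
\cN(\bar\psi)\le e^{Cr}\|\psi\|_{C^1}.
\end{equation}

Now fix $s\in\Gamma\setminus\{1\}$. Let $\ell$ be the word length on $\Gamma$ with respect to the union of $S$ and the conjugacy classes of $s^{\pm1}$. For $g,g'\in G$, define
\begin{gather*}
D(g,g')=\inf_{\gamma,\gamma'\in\Gamma}\big(d(g,\gamma)+c_0^{-1}\ell(\gamma^{-1}\gamma')+d(\gamma',g')\big),\\
L_g(\Gamma g')=D(g',g'g),\qquad F(g)=\int_XL_g\,dm .
\end{gather*}
The function $L_g$ on $X$ is well defined, because $D(\gamma g,\gamma g')=D(g,g')$ for $\gamma\in\Gamma$.

\begin{lem}\label{basic}
The following hold.
\begin{enumerate}
\item $D$ is symmetric, is $1$-Lipschitz in each variable, and satisfies the triangle inequality. Moreover, $D(1,\gamma)=c_0^{-1}\ell(\gamma)$ for $\gamma\in\Gamma$.
\item $|D(g,sg')-D(g,g')|\le1$.
\item $\cN(L_g)\le e^{C(1+|g|)}$ and $0\le F(g)\le|g|+C$.
\item $F(gg')\le F(g)+F(g')$ and $|F(g'gg'')-F(g)|\le|g'|+|g''|$.
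\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the definition and the inequality $c_0^{-1}\ell(\gamma^{-1}\gamma')\le d(\gamma,\gamma')$, which holds by (K1). For (2), replace $\gamma'$ by $s\gamma'$ in the definition of $D(g,sg')$, and use $\gamma^{-1}s\gamma'=(\gamma^{-1}s\gamma)(\gamma^{-1}\gamma')$. Part (3) follows from (K2) and the inequalities
\[
0\le L_g\le2h+|g|,\qquad |L_g(xg')-L_g(x)|\le|g'|+|g^{-1}g'g|.
\]
For (4), integrate $L_{gg'}(x)\le L_g(x)+L_{g'}(xg)$ and $|L_{g'gg''}(x)-L_g(xg')|\le|g'|+|g''|$.
\end{proof}

The two halves of the proof are the following propositions. They are proved in Sections \ref{sec:average} and \ref{sec:worst}.

\begin{prop}\label{average}
For every $g\in G$, we have $F(g)\le C\lambda(|g|)+e^{C|s|_S}$.
\end{prop}

\begin{prop}\label{worst}
For every $\gamma\in\Gamma$, we have $\ell(\gamma)\le C+C\sup\{F(g):|g|\le|\gamma|+2\}$.
\end{prop}

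\begin{proof}[Proof of Theorem \ref{main}]
Put $n=|\gamma|_S$; we may assume that $n\ge1$. Since $|\gamma|\le Cn$, the two propositions give a constant $C_1$ such that
\[
\ell(\gamma)\le C_1\lambda(n)+e^{C_1|s|_S}.
\]
As $|s|_S\ge1$, there is a constant $C_2$ such that $n\ge e^{C_2|s|_S}$ implies
\[
\ell(\gamma)\le(C_1+1)\lambda(n)\le n/2 .
\]
In that case, take a word realizing $\ell(\gamma)$ and move the conjugates of $s^{\pm1}$ to the right, using $\sigma x=x(x^{-1}\sigma x)$. This writes $\gamma$ as an element of word length at most $n/2$ followed by at most $(C_1+1)\lambda(n)$ conjugates of $s^{\pm1}$.

Repeat this with the first factor until its length is less than $e^{C_2|s|_S}$. The total number of conjugates is at most $(C_1+1)\sum_{j\ge0}\lambda(2^{-j}n)$. In this sum, the terms with $2^{-j}n\ge\sqrt n$ contribute at most $4\lambda(n)$. The others contribute at most $C\sqrt n\le C\lambda(n)$.
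\end{proof}

\begin{proof}[Proof of Corollary \ref{vanishing}]
Apply Theorem \ref{main} to a non-central $s\in S$. It shows that every $\gamma$ is a product of at most $C\lambda(|\gamma|_S)$ conjugates of elements of $S$. This proves (1).

Let $\phi$ be semi-homogeneous and satisfy \eqref{pqm}. Then $\phi(gf^ng^{-1})-\phi(f^n)$ is bounded in $n$, so $\phi$ is conjugation-invariant. On a product of $k$ conjugates of elements of $S$, we therefore have $|\phi|\le k\max_S(|\phi|+\nu)$. Hence $n\phi(\gamma)=\phi(\gamma^n)=o(n)$, which proves (2).

For (3), let $s$ be a non-central value of $W$. One exists because $\Gamma$ contains a non-abelian free group. If $\gamma\in W(\Gamma)$, then $\gamma_0$ lies in a fixed finite subset of $W(\Gamma)$, and each $\sigma_j$ is a value of $W^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{duality}]
In this proof $G$ is not assumed to be adjoint. The group $Z_\Gamma=\Gamma\cap Z(G)$ has finite index in the finitely generated group $Z(G)$, and $\Gamma/Z_\Gamma$ is a higher rank lattice in $\Ad G$. Put $E=Z_\Gamma\otimes\R$. The central extension $G\to\Ad G$ is given by a bounded cocycle \cite{GW}, \cite[Section 5]{dlS}. So there is a homogeneous quasimorphism $\rot\colon\Gamma\to E$ with $\rot(z)=z\otimes1$ for $z\in Z_\Gamma$. On $Z_\Gamma$, the function $s\nu$ is subadditive and satisfies $s\nu(z^n)=|n|s\nu(z)$. It therefore induces a seminorm $p$ on $E$.

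Apply Theorem \ref{main} to $\Gamma/Z_\Gamma$. We get $\gamma^n=z_ne_n$, where $z_n\in Z_\Gamma$ and $e_n$ is a product of $o(n)$ conjugates of elements of a fixed finite set. Thus $\nu(e_n)=o(n)$ and $\rot(e_n)=o(n)$. Since $z_n$ commutes with $e_n$,
\[
n\,s\nu(\gamma)=p(z_n\otimes1)+o(n),\qquad n\rot(\gamma)=z_n\otimes1+o(n).
\]
Hence $s\nu=p\circ\rot$ on $\Gamma$.

By the Hahn--Banach theorem, there is a linear form $f\le p$ on $E$ with $f(\rot\gamma)=p(\rot\gamma)$. Then $\phi=f\circ\rot$ satisfies $\phi\le s\nu\le\nu$ and $\phi(\gamma)=s\nu(\gamma)$. Conversely, every homogeneous $\phi\le\nu$ satisfies $\phi\le s\nu$.
\end{proof}

\section{Proof that the average is sublinear}\label{sec:average}

Fix an index $i$, and put $H=H_i$ and $a_t=\exp(tH)$. Let $Z$ be the centralizer of $H$ in $G$. The rank assumption enters this section through the following lemma.

\begin{lem}\label{concentration}
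For all $t\in\R$ and $y\in G$, we have $\|L_{a_ty}-F(a_ty)\|_2\le C+2|y|$.
\end{lem}

\begin{proof}
Choose $j\ne i$ and a non-zero vector $E$ in the root space of $\alpha_j$. Then $E$ and $\theta E$ generate a copy of $\mathfrak{sl}_2(\R)$ which commutes with $H$. So $Z$ contains a closed copy of $\mathrm{SL}_2(\R)$ or $\mathrm{PSL}_2(\R)$, and hence a discrete free group $\Lambda$ on two generators $b_1,b_2$.

Let $L^2_0(X)$ be the space of functions of mean zero. Those with $\cN<\infty$ are dense in it. By \eqref{mix} and the exponential bound on the number of elements of $\Lambda$ in a ball, their matrix coefficients lie in $\ell^{2k}(\Lambda)$ for a fixed integer $k$. Hence the $k$-th tensor power of $L^2_0(X)$ is weakly contained in the regular representation of $\Lambda$ \cite{CHH}. As $\Lambda$ is not amenable, this tensor power has no almost invariant vectors, and neither does $L^2_0(X)$. In other words,
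\[
\Big\|\varphi-\int_X\varphi\,dm\Big\|_2\le C\max_{b\in\{b_1,b_2\}}\|\varphi(\,\cdot\,b)-\varphi\|_2\qquad(\varphi\in L^2(X)).
\]

For $b\in Z$, we have $L_{a_t}(\Gamma gb)=D(gb,ga_tb)$. This differs from $L_{a_t}(\Gamma g)$ by at most $2|b|$, whatever $t$ is. The case $y=1$ follows. For general $y$, use $|L_{a_ty}-L_{a_t}|\le|y|$.
\end{proof}

Let $\fn^+$ and $\fn^-$ be the sums of the positive and of the negative eigenspaces of $\operatorname{ad}H$, and put $N^\pm=\exp\fn^\pm$. Let $v$ be a unit vector in the line $\bigwedge^{\dim\fn^+}\fn^+\subset\bigwedge^{\dim\fn^+}\fg$, and define
\[
\Delta(q)=\langle qv,v\rangle\qquad(q\in G).
\]
The transpose of $g\in G$ is $\theta(g)^{-1}$. The group $N^+$ fixes $v$, and $z\in Z$ multiplies $v$ by $\Delta(z)=\det(z|_{\fn^+})$. Thus $\Delta(uzn)=\Delta(z)$ for $u\in N^-$ and $n\in N^+$.

By the Bruhat decomposition, $\{\Delta\ne0\}$ is the open dense cell $\Omega=N^-ZN^+$. For the corresponding algebraic groups, multiplication is an isomorphism of varieties from the product onto the cell. Consequently, the matrix entries of the three factors of $q\in\Omega$ are polynomials in the entries of $q$ and in $\Delta(q)^{-1}$.

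\begin{lem}\label{large}
For every $R\ge|s|_S$, there is $g_0\in G$ with $|g_0|\le CR$ and $|\Delta(g_0^{-1}sg_0)|\ge e^R$.
\end{lem}

\begin{proof}
Let $V$ be the span of $Gv$, and let $\pi$ be the representation of $G$ on $V$. For $T\in\operatorname{End}(V)$, put $f_T(g)=\langle g^{-1}Tgv,v\rangle$, and let $\eta(T)$ be the distance from $T$ to the scalar operators.

\emph{Step 1: if $f_T$ is constant, then $T$ is scalar.} After subtracting a scalar, we may assume that $f_T=0$. Suppose that $g_1^{-1}g_2=uzn\in\Omega$. Then
\[
\langle Tg_2v,\theta(g_1)v\rangle=\langle g_1^{-1}Tg_2v,v\rangle=\Delta(z)f_T(g_1u)=0 .
\]
By density, the left side vanishes for all $g_1,g_2\in G$. Hence $T=0$.

\emph{Step 2: $\eta(\pi(s))\ge e^{-C|s|_S}$.} The vector $H$ lies in a simple ideal $\fg_1$. Since $\Gamma$ is irreducible, $s$ acts non-trivially on $\fg_1$. Use the basis of $\fg_1$ given by (K3). The entries of the elements of $S$ lie in one number field and have a common denominator $q\in\mathbb{N}$. A non-zero entry of $q^{|s|_S}(s-1)|_{\fg_1}$ is then an algebraic integer in that field. Its conjugates have absolute value at most $e^{C|s|_S}$, and their product is a non-zero integer. Therefore $\|(s-1)|_{\fg_1}\|\ge e^{-C|s|_S}$.

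Since $d\pi(H)\neq0$, the map $d\pi$ is injective on $\fg_1$. For $Y\in\fg_1$ and $c\in\R$,
\[
d\pi(sY-Y)=[\pi(s)-c,\,d\pi(Y)]\,\pi(s)^{-1}.
\]
So $\|(s-1)|_{\fg_1}\|\le e^{C|s|_S}\eta(\pi(s))$, which proves the claim.

\emph{Step 3.} Let $g\in G$ and let $E\in\fg$ be nilpotent. Then $\tau\mapsto f_T(g\exp\tau E)$ is a polynomial of bounded degree. Its coefficients of positive degree are linear forms in $T$ which vanish on scalars. Since $G$ is generated by unipotent one-parameter subgroups, Step 1 shows that the common kernel of all these forms consists exactly of the scalars. As $\operatorname{End}(V)$ is finite-dimensional, a fixed finite set of pairs $(g,E)$ already gives this kernel. So for every $T$, one of these finitely many polynomials has a coefficient of positive degree with absolute value at least $\eta(T)/C$.

By equivalence of norms on polynomials of bounded degree, this polynomial has absolute value at least $M\eta(T)/C$ somewhere on $[-M,M]$, for every $M\ge1$. Take $T=\pi(s)$ and $M=e^{C'R}$ with a large constant $C'$. By Step 2, we obtain $g_0=g\exp\tau E$ with $|\Delta(g_0^{-1}sg_0)|\ge e^R$ and $|g_0|\le C(1+\log M)\le CR$.
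\end{proof}

The next lemma is the key step. We cut an orbit segment of $a_t$ where it passes near $\Gamma g_0$, and apply $s$ to its second half. Up to small errors at the ends, the result is a segment of a different shape.

\begin{lem}\label{surgery}
Let $R\ge|s|_S$. There is $z_0\in Z$ with $|z_0|\le CR$ and $|\Delta(z_0)|\ge e^R$ such that, for every $b\ge1$,
\[
|F(a_tz_0y)-F(a_ty)|\le5\qquad\text{whenever } y\in Z,\quad |y|\le bR,\quad t\ge e^{C_bR}.
\]
Here $C_b$ may depend on $b$, but not on $s$ or $R$.
\end{lem}

\begin{proof}
\emph{Step 1: a change of variables.} Let $U_s=\{g\in G:g^{-1}sg\in\Omega\}$. For $g\in U_s$, write
\[
g^{-1}sg=u(g)z(g)n(g)\in N^-ZN^+,\qquad \Phi_s(g)=g\,u(g).
\]
Abbreviate the factors to $u,z,n$, and put $g'=\Phi_s(g)$. Then
\[
g'^{-1}s^{-1}g'=u^{-1}\cdot z^{-1}\cdot(zn^{-1}z^{-1}).
\]
So $\Phi_s$ is a diffeomorphism $U_s\to U_{s^{-1}}$ with inverse $\Phi_{s^{-1}}$, and
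\begin{equation}\label{inverse}
\Delta(g'^{-1}s^{-1}g')=\Delta(g^{-1}sg)^{-1}.
\end{equation}

The entries of $u^{\pm1},z^{\pm1},n^{\pm1}$ are fixed polynomials in the entries of $s$ and $g$ and in $\Delta(g^{-1}sg)^{-1}$. The same is true of their left-invariant derivatives in $g$, and of the Jacobian of $\Phi_s$ in a left-invariant frame. Note that $|s|\le CR$. Hence, on a region where $|g|\le CR$ and $|\Delta(g^{-1}sg)|\ge e^{-CR}$, all these functions and their first derivatives are bounded by $e^{C'R}$ for a constant $C'$. The same statement holds for $s^{-1}$.

Take $g_0$ from Lemma \ref{large} and put $z_0=z(g_0)$. Then $|z_0|\le CR$ and $|\Delta(z_0)|\ge e^R$. For the rest of this proof, constants may also depend on $b$. Let $B$ be the ball of radius $e^{-C''R}$ about $g_0$. If the constant $C''$ is large enough, then for $g\in B$ and $|y|\le bR$,
\begin{equation}\label{onB}
\begin{gathered}
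1\le|\Delta(g^{-1}sg)|\le e^{CR},\qquad d(z(g)y,z_0y)\le1,\\
\|\log u(g)\|+\|\log n(g)\|\le e^{CR}.
\end{gathered}
\end{equation}

Choose a smooth probability density $\psi$ supported in $B$ with $\|\psi\|_{C^1}\le e^{CR}$. Its push-forward under $\Phi_s$ is the smooth probability density
\[
\psi'=(\psi\circ\Phi_{s^{-1}})\,|\operatorname{Jac}\Phi_{s^{-1}}|,
\]
which is supported in $\{|g'|\le CR\}$. By \eqref{inverse} and \eqref{onB}, the derivative bounds for $s^{-1}$ apply on this support. So $\|\psi'\|_{C^1}\le e^{CR}$, and \eqref{period} gives
\begin{equation}\label{psi}
\cN(\bar\psi)+\cN(\bar\psi')\le e^{CR}.
\end{equation}

\emph{Step 2: comparison of two segments.} Let $J$ be the set of integers in $[t/3,2t/3]$. For $g\in B$ and $j\in J$, we have $sg=g'zn$, and hence
\begin{align*}
g'a_{-j}&=ga_{-j}\cdot(a_jua_{-j}),\\
sga_{t-j}y&=g'a_{t-j}zy\cdot(y^{-1}a_{j-t}na_{t-j}y).
\end{align*}
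Conjugation by $a_j$ contracts $\fn^-$, and conjugation by $a_{j-t}$ contracts $\fn^+$, by a factor of at most $e^{-t/C}$. By \eqref{onB}, both elements in parentheses are therefore within distance $1$ of the identity once $t\ge CR$. Lemma \ref{basic}(1),(2) and \eqref{onB} now give
\[
\big|D(ga_{-j},\,ga_{t-j}y)-D(g'a_{-j},\,g'a_{t-j}z_0y)\big|\le4 .
\]
That is,
\begin{equation}\label{pointwise}
\big|L_{a_ty}(\Gamma ga_{-j})-L_{a_tz_0y}(\Gamma g'a_{-j})\big|\le4 .
\end{equation}

\emph{Step 3: averaging over the position of the cut.} Put
\[
\Psi(x)=\frac1{\#J}\sum_{j\in J}\bar\psi(xa_j),\qquad \Psi'(x)=\frac1{\#J}\sum_{j\in J}\bar\psi'(xa_j).
\]
Integrating \eqref{pointwise} against $\psi(g)\,dg$ and averaging over $j$, we get
\begin{equation}\label{weighted}
\Big|\int_X\Psi L_{a_ty}\,dm-\int_X\Psi'L_{a_tz_0y}\,dm\Big|\le4 .
\end{equation}
The function $\Psi$ has mean $1$. By \eqref{mix} and \eqref{psi},
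\[
\|\Psi-1\|_2^2\le\frac{e^{CR}}{(\#J)^2}\sum_{j,j'\in J}e^{-\delta|j-j'|}\le\frac{e^{CR}}t .
\]
Lemma \ref{concentration} and the Cauchy--Schwarz inequality give
\[
\Big|\int_X\Psi L_{a_ty}\,dm-F(a_ty)\Big|=\Big|\int_X(\Psi-1)\big(L_{a_ty}-F(a_ty)\big)\,dm\Big|\le\frac{e^{CR}}{\sqrt t}.
\]
The same bound holds with $\Psi'$ and $z_0y$ in place of $\Psi$ and $y$. If $t\ge e^{C_bR}$ with $C_b$ large, both errors are at most $1/2$. The lemma follows from \eqref{weighted}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{average}]
Let $R\ge|s|_S$, and take $z_0$ from Lemma \ref{surgery}. We first combine boundedly many applications of that lemma into a move along the flow $a_t$.

By the Cartan decomposition of $Z$, we have $z_0\in(K\cap Z)\exp(Y)(K\cap Z)$ for some $Y\in\fa$ with $\|Y\|\le CR$. Let $W_Z$ be the finite group generated by the reflections in the roots $\alpha_j$, $j\ne i$. Its elements have representatives in $K\cap Z$, and its fixed space in $\fa$ is $\R H$. Thus
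\[
\sum_{w\in W_Z}wY=rH
\]
for some $r\in\R$. The homomorphism $\log|\Delta|\colon Z\to\R$ vanishes on the compact group $K\cap Z$. So $r\log\Delta(a_1)=\#W_Z\cdot\log|\Delta(z_0)|\ge R$. Since $\Delta(a_1)>1$, we obtain
\[
R/C\le r\le CR .
\]

For $w\in W_Z$, write $\exp(wY)=kz_0k'$ with $k,k'\in K\cap Z$. Let $Y'\in\fa$ satisfy $\|Y'\|\le\#W_Z\cdot\|Y\|$, and put $y=k'\exp Y'$. Then $|y|\le bR$ for a constant $b$ independent of $s$ and $R$, and
\[
a_t\exp(wY+Y')=k\,a_tz_0y,\qquad a_ty=k'a_t\exp Y'.
\]
By Lemmas \ref{surgery} and \ref{basic}(4),
\[
|F(a_t\exp(wY+Y'))-F(a_t\exp Y')|\le C\qquad(t\ge e^{C_bR}).
\]
Adding the vectors $wY$ one at a time, we conclude that
\begin{equation}\label{increment}
F(a_{t+r})\le F(a_t)+C\qquad(t\ge e^{C_bR}).
\end{equation}

Let $T\ge e^{2C_b|s|_S}$, and choose $R=(\log T)/(2C_b)$, so that $e^{C_bR}=\sqrt T$. Use \eqref{increment} to descend from $T$, in steps of size $r$, to the interval $[\sqrt T,\sqrt T+r)$. By Lemma \ref{basic}(3),
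\[
F(a_T)\le CT/r+\sqrt T+r+C\le C\lambda(T).
\]
For $0\le T\le e^{2C_b|s|_S}$, the same lemma gives $F(a_T)\le e^{C|s|_S}$.

These bounds hold for every index $i$. Every $g\in G$ lies in $K\exp(\sum_it_iH_i)K$ for some numbers $0\le t_i\le C(1+|g|)$. The proposition now follows from Lemma \ref{basic}(4).
\end{proof}

\section{Proof that the average controls every element}\label{sec:worst}

We join $1$ to $\gamma$ by a random path with boundedly many segments, each of which is typical in $X$. This uses the rank assumption in a second way, through the well-known linear divergence of $G$. We include a proof of that fact.

\begin{lem}\label{divergence}
There is $c_1\ge1$ with the following property. If $\rho\ge c_1$ and $|p|,|p'|\in[\rho,3\rho]$, then $p$ and $p'$ are joined in $\{g\in G:|g|\ge\rho/2\}$ by a path of length at most $c_1\rho$.
\end{lem}

\begin{proof}
Let $G=KAN$ be the Iwasawa decomposition. Let $P_j$ be the standard parabolic subgroup whose Levi factor is the centralizer of $\ker\alpha_j$, and put $K_j=K\cap P_j$. Then $P_j=K_jAN$, and $K_j$ centralizes $H_i$ for $i\neq j$. By the Bruhat decomposition, every element of $G$ lies in a product
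\[
P_{j_1}\cdots P_{j_q}=K_{j_1}\cdots K_{j_q}AN
\]
with $q$ bounded. Hence every $k\in K$ is a product $k_1\cdots k_q$ of boundedly many elements of $K$, each of which centralizes some $H_i$.

We use two kinds of moves. First, right multiplication by an element of $K$ is realized by a path of bounded length. Second, let $k\in K$, and let $Y,Y'\in\fa$ have norms in $[3\rho/4,4\rho]$. Since $\dim\fa\ge2$, there is a path from $Y$ to $Y'$ in this shell of length at most $C\rho$. It gives a path from $k\exp Y$ to $k\exp Y'$ of the same length.

Write $p=k_1\cdots k_q\exp(Y)k'$ with $k'\in K$ and $k_1,\dots,k_q$ as above. For large $\rho$, the vector $Y$ lies in the shell. Remove $k'$ by a move of the first kind. If $k_q$ centralizes $H_i$, use a move of the second kind to reach
\[
k_1\cdots k_q\exp(\rho H_i)=k_1\cdots k_{q-1}\exp(\rho H_i)k_q,
\]
and then remove $k_q$. Continuing in this way, we reach $\exp(\rho H_1)$ after boundedly many moves. Along the whole path, $|g|\ge3\rho/4-C$, which is at least $\rho/2$ for large $\rho$. Do the same for $p'$.
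\end{proof}

\begin{proof}[Proof of Proposition \ref{worst}]
Put $t=|\gamma|+2$ and $F^*=\sup_{|g|\le t}F(g)$. Fix a smooth probability density $\varphi$ on $G$, independent of $\gamma$ and supported in $\{|g|\le1\}$. Let $Q\ge c_1$ be an integer constant, to be chosen below, and put $b=\exp(2QtH_1)$. For $|g_1|,|g_2|\le1$, Lemma \ref{basic}(1) gives
\begin{equation}\label{three}
c_0^{-1}\ell(\gamma)\le2+D(g_1,g_1b)+D(g_1b,\gamma g_2b)+D(g_2,g_2b).
\end{equation}
We integrate this against $\varphi(g_1)\varphi(g_2)\,dg_1dg_2$. The terms $D(g_1,g_1b)$ and $D(g_2,g_2b)$ each contribute
\[
\int_X\bar\varphi L_b\,dm\le\|\bar\varphi\|_\infty F(b)\le CQF^*,
\]
by subadditivity of $F$.

In the remaining term, substitute $w=g_1^{-1}\gamma g_2$. Its integral becomes
\[
I=\int_G\int_G\varphi_w(g)\,D(gb,gwb)\,dg\,dw,\qquad\text{where }\varphi_w(g)=\varphi(g)\varphi(\gamma^{-1}gw).
\]
Here $\iint\varphi_w(g)\,dg\,dw=1$, and $\varphi_w=0$ unless $|w|\le t$. Also $\|\varphi_w\|_{C^1}\le e^{Ct}$, so $\cN(\bar\varphi_w)\le e^{Ct}$ by \eqref{period}.

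Fix $w$ with $|w|\le t$. Apply Lemma \ref{divergence} with $\rho=Qt$ to $b$ and $wb$, and subdivide the path. We get points $p_0=b,p_1,\dots,p_k=wb$ such that
\[
k\le c_1Q+1,\qquad |p_j|\ge Qt/2,\qquad |q_j|\le t,\quad\text{where }q_j=p_j^{-1}p_{j+1}.
\]
These points do not depend on $g$. By the triangle inequality, \eqref{mix} and Lemma \ref{basic}(3),
\begin{align*}
\int_G\varphi_w(g)D(gb,gwb)\,dg&\le\sum_{j=0}^{k-1}\int_X\bar\varphi_w(x)L_{q_j}(xp_j)\,dm\\
&\le(c_1Q+1)\Big(F^*\int_G\varphi_w\,dg+e^{Ct-\delta Qt/2}\Big).
\end{align*}
The last expression no longer involves the choice of path. Integrate over the ball $|w|\le t$, which has volume at most $e^{Ct}$. This gives
\[
I\le(c_1Q+1)\big(F^*+e^{C_3t-\delta Qt/2}\big),
\]
where $C_3$ does not depend on $Q$. Choose $Q\ge2C_3/\delta$. Then $I\le C(F^*+1)$, and the proposition follows from \eqref{three}.
\end{proof}

\section{Are higher rank lattices bounded? Lattices in Hofer's geometry}\label{sec:hofer}

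Let $(M,\omega)$ be a closed connected symplectic manifold. The universal cover $\widetilde{\mathrm{Ham}}(M)$ of its group of Hamiltonian diffeomorphisms carries the Hofer pseudo-norm $\|\cdot\|_H$, which is conjugation-invariant. Each non-zero idempotent $a$ of quantum homology defines an asymptotic spectral invariant $\mu_a$ on this group. It is a semi-homogeneous partial quasimorphism with respect to a multiple of a fragmentation norm \cite{EP}.

A Hamiltonian $f\colon S^1\times M\to\R$ is \emph{normalized} if it has mean zero at each time. We write $\phi_f$ for the element it generates. A compact set $\Sigma\subset M$ is \emph{stably non-displaceable} if no Hamiltonian diffeomorphism of $M\times T^*S^1$ displaces $\Sigma\times S^1$. We use a theorem of Polterovich \cite{Po}, in the form given in \cite[Section 5]{Ka2}: if $\Sigma$ is stably non-displaceable, $f$ is normalized and $f\ge c>0$ on $S^1\times\Sigma$, then $\|\phi_f^n\|_H\ge nc$ for all $n\ge1$.

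Gal and K\k{e}dra \cite{GK} showed that Hamiltonian actions of their Chevalley groups are bounded in Hofer's metric. The following statement holds for all higher rank lattices, with no restriction on the dimension or topology of $M$.

\begin{cor}
Let $\Gamma$ be a higher rank lattice and $\rho\colon\Gamma\to\widetilde{\mathrm{Ham}}(M)$ a homomorphism.
\begin{enumerate}
\item We have $\|\rho(\gamma)\|_H=O(\lambda(|\gamma|_S))$. The same holds for homomorphisms to $\mathrm{Ham}(M)$.
\item Every asymptotic spectral invariant $\mu_a$ vanishes on $\rho(\Gamma)$.
\item Let $\Sigma$ be compact and stably non-displaceable, and let $f$ be normalized and positive on $S^1\times\Sigma$. Then no positive power of $\phi_f$ lies in $\rho(\Gamma)$.
\end{enumerate}
\end{cor}

\begin{proof}
Pseudo-norms and partial quasimorphisms pull back under $\rho$, so (1) and (2) follow from Corollary \ref{vanishing}. By (1), the stabilization of $\|\cdot\|_H$ vanishes on $\rho(\Gamma)$. By Polterovich's theorem, it is positive on every positive power of $\phi_f$. This proves (3).
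\end{proof}

Our method does not give boundedness. In Lemma \ref{surgery}, gaining length $R$ requires the segment to visit a set of measure about $e^{-CR}$. On a segment of length $t$, the gain is therefore only of order $\log t$. The question of \cite{GK} remains open, as does the following weaker form of it.

\begin{prob}
Let $\Gamma$ be a cocompact higher rank lattice. Is there $\varepsilon>0$ such that every conjugation-invariant norm on $\Gamma$ is $O(|\gamma|_S^{1-\varepsilon})$?
\end{prob}

\end{document}
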